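\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\CC}{\mathbb C}
\newcommand{\mM}{\mathbb M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fri}{\mathfrak i}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fw}{\mathfrak w}
\newcommand{\hG}{\widehat G}
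\newcommand{\eps}{\varepsilon}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}
\title[Whittaker models over a two-dimensional local field]{Uniqueness of Whittaker models for reductive groups over a two-dimensional local field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a $p$-adic field, let $K=F((t))$, and let $G$ be a split reductive group. We prove an analogue for $G(K)$ of the theorem of Gelfand--Kazhdan and Shalika: at the critical level, the Whittaker space of every irreducible admissible representation has dimension at most one. For cuspidal representations of semisimple groups this holds at every level. The depth and the prime $p$ are arbitrary.

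The Whittaker space is defined as a limit over congruence levels. Whittaker functionals in the naive sense always vanish, which answers two questions of Braverman and Kazhdan.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{The setup}
Fix a finite extension $F$ of $\mathbb Q_p$, a uniformizer $\varpi$ and a nontrivial character $\psi:F\to\CC^*$. Put $K=F((t))\supset O=F[[t]]$. Let $G$ be a split connected reductive $F$-group with a Borel subgroup $B=TN$, and let $G^n\subset G(O)$ be the $n$-th congruence subgroup.

Gaitsgory and Kazhdan \cite{GK} defined smooth representations of $G(K)$ and of its central extensions on pro-vector spaces. As in \cite{BK}, our pro-vector spaces are countably presented. We use the determinant extension $\hG$ of $G(K)$ by $F^*$ attached to the adjoint representation. The \emph{level} of a representation is the character by which $F^*$ acts. The trivial character is the level zero of \cite{BK}. The \emph{critical} level is $z\mapsto|z|^{1/2}$, the level of half-densities. A representation $\Pi$ is \emph{admissible} if all the coinvariants $\Pi_{G^n}$ are ordinary vector spaces.

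\subsection{Classical results}
An irreducible smooth representation of $G(F)$ has at most one Whittaker functional up to a scalar \cite{GeK,Sh}. Kirillov models and $\Gamma$-functions rest on this theorem.

Over $K$, statements of this kind are known for particular representations of rank one groups. Braverman and Kazhdan \cite{BK} construct analogues of cuspidal representations of $\PGL(2,K)$ and compute their restrictions to the Borel subgroup. Finkelberg and Kazhdan \cite{FK} compute the corresponding $\Gamma$-functions. In the converse theorem of \cite{BK} at integral depth, multiplicity one is part of the hypothesis that a representation is ``very special''.

\subsection{What is proved here?}
Questions 2 and 5 at the end of \cite{BK} concern the space of Whittaker functionals. They ask whether its dimension can be finite and greater than one for an irreducible representation, and which module over the double affine Hecke algebra it gives for the universal principal series. As posed, both have a short answer.

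\begin{proposition}\label{naive}
Suppose that $G$ is not a torus, and let $\chi$ be a nondegenerate character of $N(K)$. Then $\Hom_{N(K)}(\Pi,\chi)=0$ for every smooth representation $\Pi$ of any level.
\end{proposition}

So a different definition is needed. We use the subgroups introduced by Raskin \cite{Ra} for categorical representations of loop groups. Fix a homomorphism $\ell:N\to\mathbb G_a$ which is nontrivial on every simple root subgroup.

\begin{definition}
\begin{enumerate}
\item For $n\ge1$ put $I_n=N(O)G^n$. Let $\psi_n$ be the character of $I_n$ which is trivial on $G^n$ and sends $u\in N(O)$ to the value of $\psi$ on the coefficient of $t^{n-1}$ in $\ell(u)$.
\item Put $\Wh_n(\Pi)=\Pi_{I_n,\psi_n}$. This is the usual Whittaker quotient of the representation $\Pi_{G^n}$ of $G(O/t^n)$.
\item The \emph{Whittaker space} $\Wh(\Pi)$ is the limit of the $\Wh_n(\Pi)$, for odd $n$, along the natural epimorphisms of Lemma~\ref{tower}.
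\end{enumerate}
\end{definition}

These functors are exact. The following is our main result. Cuspidality is defined in Definition~\ref{cusp}, in imitation of the description of cuspidal representations of $G(F)$ by types.

\begin{theorem}\label{main}
Let $\Pi$ be an irreducible admissible representation of $\hG$. Assume one of the following:
\begin{enumerate}
\item the level is critical;
\item $G$ is semisimple, $\Pi$ is cuspidal, and the level is arbitrary.
\end{enumerate}
Then $\dim\Wh_n(\Pi)\le1$ for all $n$. In particular $\dim\Wh(\Pi)\le1$.
\end{theorem}

\begin{corollary}\label{pgl2}
For $G=\PGL(2)$, every irreducible admissible representation $\Pi$ of critical level satisfies $\dim\Wh(\Pi)=1$.
\end{corollary}

\subsection{Hecke algebras}
The classical proof uses the contragredient representation and distributions on the group. We replace these by two statements about Hecke algebras. As in \cite{BK1}, a Hecke algebra is the algebra of natural endomorphisms of a functor of coinvariants at a fixed level.

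A \emph{Whittaker quotient} is a functor $\cW(\Pi)=\Pi_{P,\chi}$ together with a natural epimorphism $\Wh_n\to\cW$. Here $P$ is a pro-unipotent subgroup (see Section~\ref{defs}) and $\chi$ is a smooth character.

\begin{theorem}\label{comm}
At the critical level, $\End(\cW)$ is commutative for every Whittaker quotient $\cW$. In particular $\End(\Wh_n)$ is commutative.
\end{theorem}

\begin{theorem}\label{simple}
Let $\Pi$ be irreducible and admissible, of any level, with $\Wh_n(\Pi)\ne0$. There is a Whittaker quotient $\cW$ such that $\Wh_n(\Pi)\to\cW(\Pi)$ is bijective and $\cW(\Pi)$ is a simple $\End(\cW)$-module.
\end{theorem}

Theorem~\ref{comm} is a counterpart of the commutativity of the critical $W$-algebra \cite{FF}. In view of \cite{Kap}, it should also be compared with the commutativity of the spherical double affine Hecke algebra at $q=1$ \cite{Ob}. We prove it by applying the Gelfand--Kazhdan involution to the regular representation of \cite{GK}, with the Kostant slice in place of the Bruhat decomposition. For groups of type $A$ over finite local rings, a related theorem is proved in \cite{PS}.

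For a compact open subgroup of a $p$-adic group, the analogue of Theorem~\ref{simple} is formal. Here $I_n/G^b$ is not compact, and the integrals which should define Hecke operators diverge. We construct these operators by moving in a building. The argument uses the subgroups of Yu \cite{Yu}, described by polar elements as in \cite{KM,NY}, and a convexity argument in the style of \cite{MS}.

\subsection{Remarks}
Admissibility cannot be dropped from Theorem~\ref{main}(1), even for $G=\GL(1)$. Let $t$ and $\varpi$ act on $\CC((x))$ by $x$ and $1+x$, and let $O_F^*(1+tO)$ act trivially. The $\CC[x]$-modules $\CC((x))/x^i\CC[[x]]$ are Artinian, so every subrepresentation is given by a closed subspace. Hence this infinite-dimensional representation is irreducible.

Examples of irreducible admissible representations at all levels are given, for $\operatorname{SL}(2)$, by \cite[Proposition~4.10]{GK} and \cite{GK2}. We do not claim uniqueness for noncuspidal representations away from the critical level. The assumption $\operatorname{char}F=0$ is used throughout.

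\subsection{Organization of the paper}
Sections~\ref{defs} and~\ref{classical} are preliminary. Part~1 proves Proposition~\ref{naive} and Theorem~\ref{comm}. Part~2 proves Theorem~\ref{simple} and deduces the remaining results. Statements called Claims are standard or are quoted from the literature.

\section{Definitions and notation}\label{defs}
\subsection{The Lie algebra}
Let $\fg_F$ be the Lie algebra of $G$, and put $\fg=\fg_F\otimes K$. We write $gX$ for the adjoint action. Fix a nondegenerate invariant symmetric form on $\fg_F$ which is the Killing form on the derived algebra. For $X,Y\in\fg$, let $\langle X,Y\rangle\in F$ be the constant term of their pairing.

A \emph{lattice} is an $F$-subspace lying between two of the spaces $L_a=t^a\fg(O)$. For lattices one has $(L\cap L')^\perp=L^\perp+L'^\perp$.

Let $\cB$ be the extended building of $G(K)$. For $x\in\cB$ we have the parahoric subgroup $G_x$ and the Moy--Prasad lattices $\fg_{x,d}$, with $\fg_{x,d}^\perp=\fg_{x,(-d)+}$. Put $\fg_x=\fg_{x,0}$ and $G_x^+=\exp\fg_{x,0+}$. For a subspace $\fc\subset\fg$ put $\fc_{x,d}=\fc\cap\fg_{x,d}$.

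A \emph{pro-unipotent subgroup} is a group $U=\exp\fu$, where $\fu$ is a lattice and a subalgebra of some $\fg_{x,0+}$. If $\langle X,[\fu,\fu]\rangle=0$, then $\chi_X(\exp Y)=\psi\langle X,Y\rangle$ is a character of $U$. Two such characters $\chi_X$ of $U$ and $\chi_{X'}$ of $U'$ agree on $U\cap U'$ if and only if
\begin{equation}\label{meet}
(X+\fu^\perp)\cap(X'+\fu'^\perp)\ne\emptyset .
\end{equation}

\subsection{Representations}
An element of $\hG$ is a pair $\hat g=(g,\omega)$, where $\omega$ is a nonzero volume form on $L_a/gL_b$ for $b\gg a$. The forms for different $a,b$ are identified by means of a fixed volume form on $\fg_F$, and $F^*$ rescales $\omega$.

The stabilizer of a lattice has a canonical lift to $\hG$. The lift of a pro-unipotent subgroup is unique, because $F^*$ has no nontrivial divisible subgroup. We use these lifts without comment.

\begin{claim}[{\cite[Sections 2 and 3]{GK}, \cite[Section 7]{BK}}]\label{basic}
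\begin{enumerate}
\item On a bounded open pro-algebraic subgroup, a representation is the limit of a tower of ordinary smooth representations, each trivial on some $G^b$.
\item Twisted coinvariants of a pro-unipotent subgroup are computed termwise and are exact.
\item For an ordinary representation $V$ of $G(O)$, let $\ind V$ be the limit of the spaces of locally constant sections of the associated bundle over finite unions of Schubert varieties. Then $\Hom(\Pi,\ind V)=\Hom_{G(O)}(\Pi,V)$.
\item A strict representation, that is, one given by a tower of surjections, may be viewed as a complete linearly topologized space. Its closed invariant subspaces are subrepresentations. A continuous map between strict representations which commutes with all group elements is a morphism. Admissible representations are strict.
\end{enumerate}
\end{claim}

By (1) and (2), natural constructions with ordinary representations of bounded subgroups extend to all representations.

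\begin{lemma}\label{mono}
Let $\Pi$ be irreducible and admissible, and let $R\subsetneq\Pi$ be an open subspace.
\begin{enumerate}
\item The subspaces $\bigcap_{g\in X}gR$, for bounded $X\subset G(K)$, form a base of neighbourhoods of zero.
\item The dimension of $\Pi/R$ is at most countable.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $V=\Pi/\bigcap_{g\in G(O)}gR$. The adjoint map $\Pi\to\ind V$ is nonzero, so its kernel is the zero pro-object. This is (1). The orbit of a nonzero vector spans a dense subspace. Its image in $\Pi/R$ is countable up to scalars, because the orbit map is locally constant on each of countably many second countable spaces. This gives (2).
\end{proof}

\section{Some classical results}\label{classical}
\subsection{The Kostant slice}
\begin{claim}[\cite{Ko}]\label{kostant}
Let $(e,h,f)$ be a principal $\mathfrak{sl}_2$-triple in the Lie algebra $\fh$ of a connected reductive group $H$ in characteristic zero. Put $S=f+\fh^e$.
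\begin{enumerate}
\item The slice $S$ consists of regular elements and maps isomorphically onto $\fh/\!/H$.
\item For $\xi\in S$ one has $\fh=[\fh,\xi]\oplus\fh^e$.
\item If $\fb$ is the Borel subalgebra containing $e$ and $N$ is the corresponding maximal unipotent subgroup, then $N\times S\to f+\fb$ is an isomorphism.
\end{enumerate}
\end{claim}

\subsection{Localization}
Let a unipotent $F$-group $U$ act algebraically on a variety. Let $Y$ be a locally closed invariant set of $F$-points, and let $\mathcal F$ be an equivariant sheaf on $Y$. Write $\cS(Y)$ for the space of its compactly supported sections. The orbits are locally closed \cite[Section~6, Theorem~A]{BZ}. For the orbit $\cO$ of a point $y$ and a character $\chi$ of $U$, integration gives $\cS(\cO)_{U,\chi}=(\mathcal F_y)_{U_y,\chi}$.

\begin{lemma}\label{loc}
Suppose that $s\in\cS(Y)$ has a nonzero class in $\cS(Y)_{U,\chi}$.
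\begin{enumerate}
\item For some orbit $\cO$, the restriction of this class to $\overline\cO$ is a nonzero element of the subspace $\cS(\cO)_{U,\chi}$.
\item For some $y\in Y$, the class of $s(y)$ in $(\mathcal F_y)_{U_y,\chi}$ is nonzero.
\end{enumerate}
\end{lemma}
\begin{proof}
For a compact open subgroup $C\subset U$, let $e_C$ denote $\chi$-averaging. The class of $s$ vanishes on a closed invariant set if and only if $e_Cs$ vanishes there for large $C$. Since $e_Cs$ has compact support, Zorn's lemma gives a minimal closed invariant set $Y_0$ on which the class is nonzero.

The set $Y_0$ is not a union of two proper closed invariant subsets. So its nonempty invariant open subsets are dense, and by Baire's theorem it has a dense orbit $\cO$. This orbit is open in $Y_0$, and the class vanishes on its complement. Exactness of coinvariants gives (1).

If the classes of all the values of $s$ were zero, the same would hold for $e_Cs$. Its integral over $\cO$ would then vanish. This proves (2).
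\end{proof}

\subsection{Kirillov theory}
Let $U$ be pro-unipotent and let $X\in\fg$. A \emph{polarization} at $X$ is a subgroup $P=\exp\fp\subset U$ such that $\fp$ is a maximal isotropic subspace of $\fu$ for $\langle X,[\ ,\ ]\rangle$. Polarizations exist and satisfy $X+\fp^\perp=PX+\fu^\perp$; see \cite{CG}. Put
\[
\Phi(U,X)(V)=V_{P,\chi_X}=(V\otimes\ind_P^U\chi_X^{-1})_U .
\]
The compact induction here depends only on the $U$-orbit of $X$ modulo $\fu^\perp$ \cite[Theorem~3.6]{Mat}. Hence so does the functor $\Phi(U,X)$, up to isomorphism.

\begin{lemma}\label{kir}
Let $U\subset U'$ be pro-unipotent, and let $V$ be an ordinary representation of $U'$.
\begin{enumerate}
\item For $Y\in X+\fu^\perp$ there is a natural epimorphism $\Phi(U,X)\to\Phi(U',Y)$.
\item If $\Phi(U,X)(V)\ne0$, then $\Phi(U',Y)(V)\ne0$ for some such $Y$.
\item Suppose that every $Y'\in X+\fu^\perp$ with $\Phi(U',Y')(V)\ne0$ lies in $UY+\fu'^\perp$. Then the map in (1) is bijective on $V$.
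\end{enumerate}
\end{lemma}
\begin{proof}
Choose a chain $U=U_0\subset\dots\subset U_k=U'$ in which each group is normal of codimension one in the next. Let $\mathfrak r_i$ be the radical of $\langle Y,[\ ,\ ]\rangle$ on $\fu_i$.

If $\mathfrak r_{i+1}\subset\fu_i$, then a polarization of $U_i$ is one of $U_{i+1}$, and $\Phi(U_i,Y)=\Phi(U_{i+1},Y)$.

Otherwise $\fu_{i+1}=\fu_i+\mathfrak r_{i+1}$. A polarization $P$ of $U_{i+1}$ meets $U_i$ in a polarization $P'$, and $P/P'\simeq F$. Let $Y_c$ ($c\in F$, $Y_0=Y$) represent the extensions of $Y|_{\fu_i}$ to $\fu_{i+1}$. Then $\Phi(U_i,Y)(V)$ is a smooth representation of $P/P'$, that is, a sheaf on $F$ with stalks $\Phi(U_{i+1},Y_c)(V)$. Since $\mathfrak r_i\subset\mathfrak r_{i+1}$, no $Y_c$ with $c\ne0$ is $U_i$-conjugate to $Y$ modulo $\fu_{i+1}^\perp$.

Induction along the chain gives (1) and (2). In the situation of (3), assertion (2) shows that all stalks with $c\ne0$ vanish at every step.
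\end{proof}

\subsection{Natural sections}
Let $L$ be a connected reductive $F$-group, and let $\widetilde L$ be a double cover of $L(F)$. Unipotent radicals of parabolic subgroups lift uniquely to $\widetilde L$. Let $\langle\ ,\ \rangle$ be a nondegenerate invariant form on the Lie algebra $\fl$.

\begin{lemma}\label{sections}
The following quotient maps have linear sections which are natural in the smooth representation $\eta$ of $\widetilde L$:
\begin{enumerate}
\item $\eta\to\eta_{U}$, where $U$ is the unipotent radical of a parabolic subgroup;
\item $\eta\to\eta_{U,\chi_f}$, where $(e,h,f)$ is an $\mathfrak{sl}_2$-triple with $\fl=\bigoplus_{j\in\mathbb Z}\fl_j$, the element $h$ acts on $\fl_j$ by $2j$, and $U=\exp\fl_{>0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By second adjointness, parabolic induction is left adjoint to the exact opposite Jacquet functor. For finite covers this is proved in \cite[Section~8]{FP}. Hence parabolic induction preserves projectives. The module $\cS(U\backslash\widetilde L)$ is induced from the regular representation of a Levi subgroup, so it is projective. Thus $\cS(\widetilde L)\to\cS(U\backslash\widetilde L)$ has a right-equivariant section. Tensor it with $\eta$ over $\widetilde L$.

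(2) This is Rodier's argument \cite{Ro}. Choose $O_F$-lattices $\Lambda_j\subset\fl_j$ for $j\le0$. For $j\ge1$ put
\[
\Lambda_j=\{Y\in\fl_j:\psi\langle f,[Y,\Lambda_{1-j}]\rangle=1\}.
\]
This is an $O_F$-lattice because $\ad f$ is injective on $\fl_j$. Put $\Lambda=\bigoplus\Lambda_j$. For large $m$ consider the compact open subgroup
\[
C_m=h(\varpi)^{-m}\exp(\varpi^m\Lambda)h(\varpi)^m=C_m^+C_m^- .
\]
The factors correspond to $j\ge1$ and $j\le0$. The first increases to $U$ and the second decreases to $1$. We lift $C_m$ to $\widetilde L$ by sending $\exp Y$ to the square of a lift of $\exp(Y/2)$. Put $\chi_m(up)=\chi_f(u)$ for $u\in C_m^+$ and $p\in C_m^-$.

Let $Y,Y'$ lie in a fixed bounded set, and let $m$ be large. By the Campbell--Hausdorff formula, the commutator of the conjugates of $\exp\varpi^mY$ and $\exp\varpi^mY'$ lies in $C_m$, and $\chi_m$ takes the value $\psi\langle f,[Y,Y']\rangle$ on it. It follows that $\chi_m$ is a character. It also follows, by the choice of $\Lambda_j$, that no element of $C_{m+1}^+\setminus C_m^+$ intertwines $\chi_m$.

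The corresponding idempotents therefore satisfy $e_me_{m+1}e_m=c_me_m$ with $c_m>0$. So the maps $e_{m+1}:e_m\eta\to e_{m+1}\eta$ are injective with natural retractions. By Jacquet's criterion their colimit is $\eta_{U,\chi_f}$. This colimit is the direct sum of its first term and the kernels of the retractions. Each summand is naturally a subspace of $\eta$, which gives the section.
\end{proof}

\part{The Whittaker Hecke algebra}
\section{The Whittaker functor}
In this part $(e,h,f)$ is the principal triple in $\fg_F$ with $h=2\rho^\vee$ and $d\ell=\langle f,\cdot\rangle$, and $S$ is its Kostant slice. Thus $\psi_n=\chi_{t^{1-n}f}$. We write $\fri_n$ for the Lie algebra of $I_n$.

\begin{proof}[Proof of Proposition~\ref{naive}]
By Claim~\ref{basic}(1), a functional on $\Pi$ is invariant under some $G^b$. If it is nonzero and $\chi$-equivariant, then $\chi$ is fixed by $\alpha^\vee(1+t^b)$ for a simple root $\alpha$. Since $(1+t^b)^2-1$ is invertible in $K$, the character $\chi$ is then trivial on the root subgroup of $\alpha$. This is a contradiction.
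\end{proof}

The next lemma is a function-theoretic version of a construction in \cite{Ra}.

\begin{lemma}\label{tower}
For odd $n$ there is a natural epimorphism $\Wh_{n+2}\to\Wh_n$. If $\rho^\vee$ is a cocharacter of $T$, there is one from $\Wh_{n+1}$ to $\Wh_n$ for every $n$.
\end{lemma}
\begin{proof}
Let $x_s$ be the point at which $t^k\fg_\alpha$ has depth $k+s\operatorname{ht}(\alpha)$. For $s\ge0$ put $\fri(s)=\fn_{x_s,0}+\fg_{x_s,s+}$. Conjugation by $\rho^\vee(t)^{n-1}$ carries $(\fri(n-1),f)$ to $(\fri_n,t^{1-n}f)$.

The lattices $\fri(s)$ are right continuous in $s$ and have a discrete set of jumps. For $s>0$ and small $\eps>0$,
\[
\fri(s-\eps)=\fn_{x_s,0+}+\fg_{x_s,s}.
\]
Since $\ad f$ is injective on $\fn$, this is a polarization at $f$ of $\fn_{x_s,0}+\fg_{x_s,s}$. The latter algebra contains $\fri(s)$. Apply Lemma~\ref{kir}(1) at each jump.
\end{proof}

\begin{lemma}\label{hensel}
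One has $t^{1-n}f+\fri_n^\perp=I_n\cdot t^{1-n}S(O)$.
\end{lemma}
\begin{proof}
The left side is $t^{1-n}(f+\fb(O)+L_n)$. By Claim~\ref{kostant}(3), an element of $f+\fb(O)+L_n$ is $N(O)$-conjugate to an element of $S(O)+L_n$. By Claim~\ref{kostant}(2) and successive approximation, the latter is $G^n$-conjugate to an element of $S(O)$.
\end{proof}

\section{Commutativity at the critical level}
\subsection{The anti-involution}
Let $\theta$ be the involution of $G$ which acts on $T$ by $-w_0$ and sends $f$ to $-f$. It is the pinned automorphism attached to $-w_0$, composed with conjugation by $\rho^\vee(-1)$. Put $\sigma(g)=\theta(g)^{-1}$. Then $\sigma$ fixes $e$ and $f$, and it preserves $(I_n,\psi_n)$ and every $G(O)$-double coset. Since $\theta$ preserves $L_0$, it lifts to an involution of $\hG$ which is the identity on $F^*$. Thus $\sigma$ lifts to $\hG$ and inverts $F^*$.

\begin{lemma}\label{relevant}
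If $g\in G(K)$ intertwines $\psi_n$, then $I_ngI_n$ contains a $\sigma$-fixed element.
\end{lemma}
\begin{proof}
We use \eqref{meet} and Lemma~\ref{hensel}. After changing $g$ in its double coset, we have $gY=Y'$ with $Y,Y'\in S(O)$. By Claim~\ref{kostant}(1), $Y=Y'$. It remains to show that $\sigma$ is the identity on the centralizer of every point of $S$.

Since $\sigma$ acts on $T$ by $w_0$, it preserves invariant polynomials and semisimple conjugacy classes. It preserves $S$, and so it fixes $S$ pointwise (compare \cite{Hi}). If $Y\in S$ is regular semisimple, then $\sigma$ acts on its centralizer by an element of the Weyl group. This element fixes $Y$, so it is trivial. By Claim~\ref{kostant}(2) the scheme of centralizers is smooth over $S$. Its part over the regular semisimple locus is therefore dense.
\end{proof}

\subsection{The regular representation}
We describe the regular representation of \cite{GK} in a form which shows its symmetry at the critical level.

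A \emph{measure} on a pro-unipotent subgroup $U$ is a family of positive invariant measures on the spaces $U/G^b$, $b\gg0$. It must be compatible with the measures on $G^b/G^{b'}$ given by the fixed volume form. An element $\hat g=(g,\omega)$ carries a measure $\mu$ on $U$ to a measure $\hat g_*\mu$ on $gUg^{-1}$. By definition, the product of $\hat g_*\mu$ on $gUg^{-1}/G^a$ and $|\omega|$ on $G^a/gG^bg^{-1}$ is the conjugate of $\mu$. This is an action, and $z_*\mu=|z|^{-1}\mu$ for $z\in F^*$.

Let $X$ run through the closed finite unions of $G(O)$-double cosets, with preimages $\widehat X\subset\hG$. Let $\cS_b(X)$ consist of the locally constant functions on $\widehat X/G^b$ which have compact support modulo $F^*$ and satisfy $\phi(z\hat g)=|z|^{-1/2}\phi(\hat g)$. Put
\[
\mM=\varprojlim_{X,b}\cS_b(X)=\varprojlim_b\ind\cS(G(O)/G^b).
\]
The transition maps are restriction in $X$ and integration in $b$. Left translation $\lambda$ makes $\mM$ a strict representation of critical level. For $\phi=(\phi_b)\in\mM$ put
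\[
\phi(\hat g;U,\mu)=\int_{U/G^b}\phi_b(\hat gu)\,d\mu(u)\qquad(b\gg0).
\]
Define $\iota:\mM\to\mM$ by
\begin{equation}\label{iota}
(\iota\phi)(\hat g;U,\mu)=\phi\bigl(\sigma\hat g;\ \theta(gUg^{-1}),\ \theta_*\hat g_*\mu\bigr).
\end{equation}
Taking $U=G^a$ defines $(\iota\phi)_a$, and Fubini's theorem then gives \eqref{iota} for all $U$.

On $X$, the function $(\iota\phi)_a$ is obtained from one $\phi_b$ by integrating along the smooth map $\widehat X/G^b\to G^a\backslash\widehat X$ and composing with $\sigma$. So it is locally constant with compact support modulo $F^*$, and $\iota$ is continuous. Replacing $\hat g$ by $z\hat g$ multiplies the right side of \eqref{iota} by $|z|^{1/2}|z|^{-1}=|z|^{-1/2}$, as required. This is the step which needs the critical level.

Formula \eqref{iota} gives $\iota^2=1$. Put $\lambda'=\iota\lambda\iota$. For $k=\theta\hat h$ it also gives
\[
(\lambda'(\hat h)\phi)(\hat g;U,\mu)=\phi(\hat gk;\ k^{-1}Uk,\ k^{-1}_*\mu).
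\]
Hence $\lambda'$ is a second action of critical level, and it commutes with $\lambda$.

\begin{proposition}\label{gelfand}
The involution $\iota$ is the identity on the space $\mathbb B$ of $(I_n,\psi_n)$-coinvariants of $\mM$ for both actions.
\end{proposition}
\begin{proof}
We have $\mathbb B=\varprojlim_X\cS_n(X)_{I_n\times I_n}$. Here $(u,u')$ acts by $\phi\mapsto\phi(u^{-1}\cdot u'^{-1})$, and the character is $\psi_n(u)\psi_n(u')$. Suppose that some term contains $\beta\ne0$ with $\iota\beta=-\beta$.

Lemma~\ref{loc}(1) gives a double coset $\cO=I_ngI_n$ such that $\beta|_{\overline\cO}$ is a nonzero element of $\cS_n(\cO)_{I_n\times I_n}$. This space is then a line, and $g$ intertwines $\psi_n$. By Lemma~\ref{relevant} we may assume that $\sigma g=g$. So $\iota$ is compatible with restriction to $\overline\cO$ and acts on the line by $-1$.

The function $\Theta(zu\hat gu')=\psi_n(u)\psi_n(u')$ on the preimage of $\cO$ is well defined and $\sigma$-invariant. The line is detected by the functional $D(\phi)=\int\phi_n\Theta$, where the integral is taken against a positive invariant density. Choose $\phi=\overline\Theta\phi'$, where $\phi'$ is a nonzero compatible family of nonnegative functions with compact support in $\cO$. Then $\iota\phi=\overline\Theta\,\iota\phi'$ and $\iota\phi'\ge0$. Thus $D(\phi)>0$ and $D(\iota\phi)\ge0$, a contradiction.
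\end{proof}

\subsection{Proof of Theorem \ref{comm}}
Let $\pi:\Wh_n\to\cW=(\cdot)_{P,\chi}$ be a Whittaker quotient. After conjugation we may assume that $P\subset G(O)$.

For two functors of coinvariants $\cW_1,\cW_2$, let $\cW_1\boxtimes\cW_2$ be the quotient of $\mM$ obtained by applying $\cW_1$ to $\lambda$ and $\cW_2$ to $\lambda'$. A natural transformation $a$, evaluated on $(\mM,\lambda)$, commutes with $\lambda'$. It therefore induces a map $a\boxtimes1$ between such quotients. Define $1\boxtimes b$ in the same way. By naturality these two maps commute, and $\iota$ conjugates $a\boxtimes1$ to $1\boxtimes a$.

\emph{Step 1.} The epimorphism $\pi\boxtimes\pi:\mathbb B\to\cW\boxtimes\cW$ commutes with $\iota$. By Proposition~\ref{gelfand}, $\iota=1$ on $\cW\boxtimes\cW$. So $a\boxtimes1=1\boxtimes a$ there for every $a\in\End(\cW)$. Consequently $1\boxtimes d=0$ for every commutator $d=ab-ba$ in $\End(\cW)$.

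\emph{Step 2.} Let $\mathbb V=\cW(\mM,\lambda')$, with the action $\lambda$. We show that $\cW$ is nonzero on every nonzero strict subrepresentation $\mathbb V'\subset\mathbb V$.

The formula $\bar\phi(\hat g)=\int_P\phi(\hat g\theta(p))\chi(p)^{-1}dp$ identifies $\mathbb V$ with a space of functions on $\hG$. Evaluation at $1$ is nonzero on $\mathbb V'$ and is $(\sigma P,\chi\circ\sigma)$-equivariant. Coinvariants for $(\sigma P,\chi\circ\sigma)$ are again a quotient of $\Wh_n$. To see this, transport $\pi$ by $\theta$ and by complex conjugation, which both preserve the level. Hence $\Wh_n(\mathbb V')\ne0$.

The functor $\ker\pi$ is exact, being the kernel of an epimorphism of exact functors. So $(\ker\pi)(\mathbb V)$ is the image under $1\boxtimes\pi$ of $\ker(\pi\boxtimes1)\subset\mathbb B$. Since $\iota=1$ on $\mathbb B$, we have $\ker(\pi\boxtimes1)=\ker(1\boxtimes\pi)$, and this image is zero. Thus $\cW(\mathbb V')=\Wh_n(\mathbb V')\ne0$.

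\emph{Step 3.} The commutator $d$ acts on $\mathbb V$ by a $\lambda$-endomorphism. By Step 1 and exactness, $\cW$ vanishes on its image. By Step 2, $d$ vanishes on $\cW(\mM)$. It therefore vanishes on $\cW(\ind\cS(G(O)/G^b))$ for all $b$.

An ordinary representation $V$ of $G(O)$ is a quotient of a direct sum of copies of some $\cS(G(O)/G^b)$. The resulting images span every term of $\cW(\ind V)$, so $d$ vanishes there too.

Finally, let $\Pi|_{G(O)}=\varprojlim V_i$. The projection from $\cW(\Pi)=\varprojlim(V_i)_{P,\chi}$ to its $i$-th term factors through $\cW(\Pi)\to\cW(\ind V_i)$. Hence $d$ vanishes on $\cW(\Pi)$. \qed

\part{Types and uniqueness}
Until Section~\ref{end} the level is arbitrary.

\section{Polar elements}
\subsection{Definitions}
The field $\overline K$ consists of Puiseux series. Given $X\in\fg$, conjugate its semisimple part into $\ft\otimes\overline K$, delete the terms $t^a$ with $a\ge0$, and conjugate back. The result $X^-$ does not depend on the choices, and $(gX)^-=gX^-$. We call $\Gamma\in\fg$ \emph{polar} if $\Gamma^-=\Gamma$. Let $Z_\Gamma$ be the set of $X$ such that $X^-$ is $G(\overline K)$-conjugate to $\Gamma$.

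Fix a polar element $\Gamma$, with centralizer $H$ and $\fh=\operatorname{Lie}H$. For $r>0$ let $\fm^r\subset\fg$ be the subspace on which the eigenvalues of $\ad\Gamma$ have valuation $-r$, and put $\fm^0=\fh$. Then $\fg=\bigoplus\fm^r$ is an orthogonal decomposition, and
\begin{equation}\label{bracket}
[\fm^{r'},\fm^r]\subset\fm^r\quad(r'<r),\qquad[\fm^r,\fm^r]\subset\textstyle\bigoplus_{r'\le r}\fm^{r'}.
\end{equation}

Every finite extension of $K$ is tame. So the extended building $\cB_H$ of $H$ is a closed convex subset of $\cB$; see \cite[Section~2]{Yu}. After a finite Galois extension, any two of its points lie in the apartment of a split maximal torus of $H$. For $y\in\cB_H$ it follows that $\fg_{y,d}=\bigoplus\fm^r_{y,d}$, and that $\ad\Gamma$ maps $\fm^r_{y,d}$ bijectively onto $\fm^r_{y,d-r}$ for $r>0$.

\begin{definition}
For $y\in\cB_H$ put
\begin{enumerate}
\item $\fj_y^+=\bigoplus_{r\ge0}\fm^r_{y,(r/2)+}$ and $J_y^+=\exp\fj_y^+$;
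\item $\fj_y^u=\fh_{y,0+}\oplus\bigoplus_{r>0}\fm^r_{y,r/2}$ and $J_y^u=\exp\fj_y^u$;
\item $J_y=(H(K)\cap G_y)J_y^u$, with Lie algebra $\fj_y$;
\item $\Phi_y(\Pi)=\Pi_{J_y^+,\chi_\Gamma}$.
\end{enumerate}
\end{definition}

By \eqref{bracket} these are groups, $J_y$ normalizes $(J_y^+,\chi_\Gamma)$, and $J_y^u/J_y^+$ is commutative. The form $\langle\Gamma,[\ ,\ ]\rangle$ is nondegenerate on $\fw=\fj_y^u/\fj_y^+$.

\begin{definition}\label{cusp}
Let $G$ be semisimple. A representation $\Pi$ is \emph{cuspidal} if the set $\{y\in\cB_H:\Phi_y(\Pi)\ne0\}$ is discrete for every polar $\Gamma$.
\end{definition}

\subsection{Intertwining}
Let $r_0$ be the least $r>0$ with $\fm^r\ne0$. If there is none, put $r_0=\infty$.

\begin{lemma}\label{conj}
Let $y\in\cB_H$ and $\xi\in\fh_{y,-\eps}$, where $0\le\eps<r_0$. Then
\[
\Gamma+\xi+(\fj_y^+)^\perp\subset J_y^u\cdot(\Gamma+\xi+\fh_{y,0}).
\]
\end{lemma}
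\begin{proof}
Put $\fm(a)=\bigoplus_{r>0}\fm^r_{y,a-r/2}$, so that $(\fj_y^+)^\perp=\fh_{y,0}+\fm(0)$. Let $X=\Gamma+\xi'+E$ with $\xi'\in\xi+\fh_{y,0}$, $E\in\fm(a)$ and $a\ge0$. Write $E=[Y,\Gamma]$ with $Y\in\bigoplus_{r>0}\fm^r_{y,a+r/2}$. Put $\delta=\min(r_0/2,r_0-\eps)$. By \eqref{bracket},
\[
[Y,\fh_{y,-\eps}]\subset\fm(a+\delta),\qquad[Y,\fm(0)]\subset\fh_{y,a}+\fm(a+\delta).
\]
Hence $\exp(-Y)X\in\Gamma+\xi'+\fh_{y,a}+\fm(a+\delta)$. Iterate and pass to the limit.
\end{proof}

\begin{corollary}\label{intertw}
Let $x,y\in\cB_H$.
\begin{enumerate}
\item One has $\Gamma+(\fj_y^+)^\perp\subset Z_\Gamma$.
\item If $g(\Gamma+(\fj_y^+)^\perp)$ meets $\Gamma+(\fj_x^+)^\perp$, then $g\in J_x^uH(K)J_y^u$.
\end{enumerate}
\end{corollary}
\begin{proof}
An element $A\in\fh_{y,0}$ commutes with $\Gamma$ and has integral eigenvalues, so $(\Gamma+A)^-=\Gamma$. Now apply Lemma~\ref{conj} with $\xi=0$ and take polar parts.
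\end{proof}

\subsection{Compact supports}
Let $\Pi$ be admissible, and let $R\subset\Pi$ be the preimage of a $J_y$-stable subspace of $\Phi_y(\Pi)$. The spaces $\Pi/gR$ are the fibers of an equivariant sheaf on $G(K)/J_y$. Each $v\in\Pi$ defines a section of this sheaf.

\begin{lemma}\label{compact}
Let $X$ be a closed finite union of $G_y$-double cosets. The section defined by $v$ has compact support on $X/J_y$.
\end{lemma}
\begin{proof}
\emph{Step 1: the $G_y$-orbit of $\Gamma$ in $\fg/\fg_y$ is Zariski closed.} The orbit of $Y$ has dimension $\dim([Y,\fg_y]+\fg_y)/\fg_y$. This is the largest order of a pole of a minor of $\ad Y$ in an $O$-basis of $\fg_y$. Let $k$ be the rank of $\ad\Gamma$, and let $c(Y)$ be the sum of the principal $k\times k$ minors of $\ad Y$. The orbit of $\Gamma$ has dimension $\sum r\dim_K\fm^r$, which is the order of the pole of $c(\Gamma)$.

By Lemma~\ref{conj}, $c(Y)\in c(\Gamma)(1+tO)$ for $Y\in G_y\Gamma+\fg_y$. This condition is closed. So no orbit in the closure has smaller dimension, and the orbit is closed.

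The stabilizer of $\Gamma$ modulo $\fg_y$ lies in $J_y$, by Corollary~\ref{intertw}(2). On $F$-points, the orbit map is proper modulo this stabilizer.

\emph{Step 2.} The space $X/G_y$ is compact, and the class of $g^{-1}v$ in $V=\Pi/\bigcap_{k\in G_y}kR$ is locally constant in $g$. So we may assume that $X=G_y$.

The class of $v$ in $V$ is fixed by $\exp\fc$, where $\fc$ is the preimage of a compact open additive subgroup of some $\fg_{y,0+}/\fg_{y,a}$. If $v\notin gR$, then $\chi_{g\Gamma}$ is trivial on $\exp(\fc\cap g\fj_y^+)$. By Pontryagin duality, $g(\Gamma+(\fj_y^+)^\perp)$ then meets the annihilator of $\fc$, which is a compact subset of $\fg/\fg_y$. By Lemma~\ref{conj} this subset contains $gk\Gamma$ for some $k\in J_y^u$. Step 1 finishes the proof.
\end{proof}

\begin{corollary}\label{support}
Let $\Pi$ be irreducible and admissible, with $\Phi_y(\Pi)\ne0$. If $\Phi(U,Y)(\Pi)\ne0$, then $Y+\fu^\perp$ meets $Z_\Gamma$.
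\end{corollary}
\begin{proof}
Let $R=\ker(\Pi\to\Phi_y(\Pi))$, and let $P$ be a polarization of $U$ at $Y$. By Lemma~\ref{mono}, the space $\Pi/\bigcap_{g\in X}gR$ has nonzero $(P,\chi_Y)$-coinvariants for some closed bounded $X$ with $PXG_y=X$. By Lemma~\ref{compact} it embeds in the compactly supported sections on $X/J_y$.

By Lemma~\ref{loc}, some fiber has nonzero coinvariants. So $\chi_Y$ and $\chi_{g\Gamma}$ agree on $P\cap gJ_y^+g^{-1}$ for some $g$. By \eqref{meet} and Corollary~\ref{intertw}(1), the set $Y+\fp^\perp=PY+\fu^\perp$ meets $Z_\Gamma$. Since $Z_\Gamma$ is invariant under conjugation, so does $Y+\fu^\perp$.
\end{proof}

\section{Coefficient systems on the building}
\subsection{Nearby points}
Let $y'\in\cB_H$ be sufficiently close to $y$. Then $J_y^+\subset J_{y'}^+\subset J_y$. Choose an apartment of $\cB_H$ containing both points. Choose a Levi subgroup $L$ of the identity component of the pro-algebraic group $H(K)\cap G_y$ containing the constant split torus of this apartment. It is a connected reductive $F$-group, and $\fj_y/\fj_y^+=\fl\oplus\fw$.

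The vector $y'-y$ divides the weights into positive, zero and negative ones. The lattices $\fj_{y'}^+$ and $\fj_{y'}^u$ are the preimages of $\fl_{>0}\oplus\fw_{>0}$ and $\fl_{>0}\oplus\fw_{\ge0}$. For an isotropic subspace $A$ with $\fw_{>0}\subset A\subset\fw_{\ge0}$, let $P_A$ be the subgroup corresponding to $\fl_{>0}\oplus A$.

\begin{lemma}\label{retract}
Let $f=0$, or let $f\in\fl$ be as in Lemma~\ref{sections}(2) with $y'-y$ a positive multiple of $h$. Let $V$ be a smooth representation of $J_y$ on which $J_y^+$ acts by $\chi_\Gamma$. Then $V\to V_{P_A,\chi_{\Gamma+f}}$ has a linear section which is natural in $V$. In particular $\Phi_y\to\Phi_{y'}$ has a natural section.
\end{lemma}
\begin{proof}
Let $\Omega$ be the Heisenberg representation of $J_y^u$ over $\chi_\Gamma$. Let $\widetilde L$ be the pullback of the metaplectic cover of $\operatorname{Sp}(\fw)$; it acts on $\Omega$ by the Weil representation. By the Stone--von Neumann theorem, $V=\Omega\otimes\eta$, where $\eta=\Hom_{J_y^u}(\Omega,V)$ is a smooth representation of $\widetilde L$.

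The group $U=\exp\fl_{>0}$ acts trivially on $\Omega_{\fw_{>0}}$. Indeed, it commutes with the irreducible action of the Heisenberg group of $\fw_0$, so it acts by a character. This character is invariant under a contracting torus element and is therefore trivial. Hence
\[
V_{P_A,\chi_{\Gamma+f}}=\Omega_A\otimes\eta_{U,\chi_f}.
\]
Tensor a fixed section of $\Omega\to\Omega_A$ with the section given by Lemma~\ref{sections}.
\end{proof}

\subsection{Irreducibility of the system}
\begin{definition}
A \emph{subsystem} of $\Pi$ is a family of $J_y$-stable subspaces $D_y\subset\Phi_y(\Pi)$, $y\in\cB_H$, such that
\begin{enumerate}
\item $kD_y=D_{ky}$ for $k\in H(K)$;
\item $D_{y'}$ is the image of $D_y$ whenever $y'$ is sufficiently close to $y$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{system}
Let $\Pi$ be irreducible and admissible, let $D$ be a subsystem, and let $x\in\cB_H$. Then $D_x=0$ or $D_x=\Phi_x(\Pi)$.
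\end{proposition}
\begin{proof}
Let $R_y\subset\Pi$ be the preimage of $D_y$, and put $Q_y=\Pi/R_y$. Assume that $Q_x\ne0$. For $y'$ close to $y$ we have $R_y\subset R_{y'}$ and
\begin{equation}\label{Q}
Q_{y'}=(Q_y)_{J_{y'}^+,\chi_\Gamma}.
\end{equation}

\emph{Step 1: a filtration.} Choose an integer $m\ge1$ such that $mr/2\in\mathbb Z$ whenever $\fm^r\ne0$. Subdivide $\cB$ by the hyperplanes on which a root, or a member of a fixed basis of characters of $G$, takes a value in $m^{-1}\mathbb Z$. The nonempty intersections of the resulting facets with $\cB_H$ will be called cells. They are convex, and they form finitely many $H(K)$-orbits. The groups $G_y,J_y,J_y^+$ are constant on each cell $\tau$. By \eqref{Q} so is $R_y$, and we may write $J_\tau$ and $R_\tau$.

By the Bruhat decomposition, the distances from $x$ to the translates $g\tau$ form a sequence $0=\rho_0<\rho_1<\cdots$ with no finite limit point. Put $R(-1)=R_x$ and
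\[
R(i)=\bigcap\{gR_y:\ g\in G(K),\ y\in\cB_H,\ \operatorname{dist}(x,gy)\le\rho_i\}.
\]
These subspaces are $J_x$-stable. By Lemma~\ref{mono} they form a base of neighbourhoods of zero. Since $R_y\subset R_\tau$ for $y\in\overline\tau$,
\begin{equation}\label{closer}
R(i-1)\subset R_y\quad\text{if }\operatorname{dist}(x,y)<\rho_i .
\end{equation}
We shall prove that $\Phi_x(R(i-1)/R(i))=0$ for all $i\ge0$. By exactness this gives $\Phi_x(\Pi)=\varprojlim\Phi_x(\Pi/R(i))=Q_x$, that is, $D_x=0$.

\emph{Step 2: reduction to fibers.} Let $X_\tau$ be the set of $g$ such that $g\tau$ meets the closed ball of radius $\rho_i$ about $x$. It is a finite union of $(G_x,G_\tau)$-double cosets. It is closed, because reflecting a point in a wall which separates it from $x$ does not increase its distance from $x$.

By Lemma~\ref{compact}, $R(i-1)/R(i)$ embeds in a finite sum of spaces of compactly supported sections on the $X_\tau/J_\tau$. By Lemma~\ref{loc}(2), it suffices to prove the following. If $v\in R(i-1)$ and $\operatorname{dist}(x,gy)\le\rho_i$, then $v$ has zero class in
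\[
(\Pi/gR_y)_{J_x^+\cap gJ_yg^{-1},\,\chi_\Gamma}.
\]
By \eqref{meet} and Corollary~\ref{intertw}(2), this space is zero unless $g\in J_x^uH(K)J_y^u$. After translating $v$ by $J_x^u$ and $y$ by $H(K)$, we may therefore assume that $g=1$.

\emph{Step 3: one step towards $x$.} If $y=x$, then $v\in R_y$ and we are done. Otherwise take $y'\ne y$ close to $y$ on the segment $[x,y]$. By \eqref{closer}, $v$ has zero image in $Q_{y'}$.

An affine function which vanishes at $y$ and is positive at $y'$ is positive at $x$. Decomposing into root spaces over a splitting field and taking Galois invariants, we get $\fj_{y'}^+\subset\fj_y^++\fj_x^+$. So $J_{y'}^+=J_y^+(J_{y'}^+\cap J_x^+)$. By \eqref{Q}, the space $(Q_y)_{J_x^+\cap J_y,\chi_\Gamma}$ is a quotient of $Q_{y'}$, and the class of $v$ in it is zero.
\end{proof}

\section{From the Whittaker space to a type}
\subsection{Graded slices}
A rational point $x$ of the standard apartment defines a topological grading of $\fg$ in which $t^k\fg_\alpha$ has degree $k+\alpha(x)$. By a \emph{grading} we mean a $G(K)$-conjugate of such a grading, together with the corresponding point of $\cB$.

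Over some $F((t^{1/m}))$ a grading is conjugate to the grading by powers of $t$. Hence the Jordan components of a homogeneous element are homogeneous. Taking homogeneous components in the Jacobson--Morozov theorem shows that a nilpotent element of degree $-s$ belongs to an $\mathfrak{sl}_2$-triple of degrees $(s,0,-s)$.

\begin{definition}
A \emph{datum} consists of
\begin{enumerate}
\item a grading;
\item a finite sum $\Gamma$ of commuting homogeneous semisimple elements of negative degrees;
\item a principal triple $(e,h,f)$ of degrees $(s_0,0,-s_0)$ in the centralizer $\fh$ of $\Gamma$. The triple is zero if $\fh$ is commutative.
\end{enumerate}
\end{definition}

The element $\Gamma$ is polar, and its homogeneous components are central in $\fh$. For $s\in\mathbb Q$, add $(s-s_0)j$ to the degree on the $2j$-eigenspace of $\ad h$. The result is again a grading, because $h$ is a cocharacter of the split reductive group of degree zero. Let $x_s\in\cB_H$ be its point. In this grading $f$ has degree $-s$, and the degrees of the components of $\Gamma$ are unchanged. Put
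\[
\Sigma_s=\Gamma+f+\fh^e_{x_s,-s}.
\]
The weights of $h$ on $\fh^e$ are nonnegative, so $\Sigma_s$ and $\fh^e_{x_s,0}$ increase with $s$.

Call $s>0$ \emph{allowed} if all components of $\Gamma$ have degree less than $-s$. Choose a discrete set of \emph{walls} $m^{-1}\mathbb Z$ such that $\fg_{x_s}$ and $\Sigma_s$ are constant between consecutive walls.

\begin{lemma}\label{slice}
Let $s$ be allowed, and put $x=x_s$.
\begin{enumerate}
\item Let $\xi\in\fh$ have degree $-s$, and let $\fc\subset\fh$ be a graded subspace with $\fh=[\fh,\xi]+\fc$. If $Y\in\Gamma+\xi+\fh_{x,(-s)+}$ and $d>-s$, then
\[
Y+\fg_{x,d}\subset G_x^+\cdot(Y+\fc_{x,d}).
\]
\item For any polar $\Gamma'$, the set $\Sigma_s\cap Z_{\Gamma'}$ lies in one coset of $\fg_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) An error term of degree $d'\ge d$ can be written as
\[
c+[Y_0,\xi]+\sum_{r>0}[Y_r,\Gamma],\qquad c\in\fc_{x,d'},\quad Y_0\in\fh_{x,d'+s},\quad Y_r\in\fm^r_{x,d'+r}.
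\]
Conjugate by $\exp(-\sum_{r\ge0}Y_r)\in G_x^+$. Since every $r>0$ which occurs exceeds $s$, this replaces the error by $c$ and terms of higher degree. Iterate.

(2) Extend scalars and conjugate so that the grading is by powers of $t$. Then $\fh$ and $(t^{-s}e,h,t^sf)$ are constant. Let $Y,Y'\in\Sigma_s\cap Z_{\Gamma'}$. The elements $t^s(Y-\Gamma)$ and $t^s(Y'-\Gamma)$ are integral points of a constant Kostant slice of $\fh$. So the semisimple parts of $Y-\Gamma$ and $Y'-\Gamma$ are $H$-conjugate to elements $a,a'$ of valuation at least $-s$ in a constant Cartan subalgebra.

For some $w$ in the Weyl group of $G$, the difference $w(\Gamma+a)-(\Gamma+a')$ is integral. Comparing the terms of degree less than $-s$ gives $w\Gamma=\Gamma$, so $w$ lies in the Weyl group of $H$. Hence the $H$-invariants of $t^sa$ and $t^sa'$ are congruent modulo $t^s$. By Claim~\ref{kostant}(1), $Y-Y'$ is integral.
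\end{proof}

\subsection{The descent}
\begin{proposition}\label{descent}
Let $\Pi$ be irreducible and admissible, with $\Wh_n(\Pi)\ne0$. There is a datum for which the functor $\cW=\Phi(G_z^+,\Gamma+f)$, where $z=x_\eps$ and $\eps>0$ is small, has the following properties.
\begin{enumerate}
\item It is a retract of $\Phi_y$, where $y=x_0$. More precisely, it has the form $(\Phi_y)_{P_A,\chi_{\Gamma+f}}$ of Lemma~\ref{retract}.
\item There is a natural epimorphism $\Wh_n\to\cW$ which is bijective on $\Pi$.
\end{enumerate}
\end{proposition}
\begin{proof}
Property (1) holds for every datum. By Lemma~\ref{conj} with $\xi=f$ and Lemma~\ref{kir}(3), we have $\cW\simeq\Phi(J_z^u,\Gamma+f)$. Take for $\fl$ the degree zero part of $\fh$ at $y$; it contains $e,h,f$. If $A$ is Lagrangian, then $P_A$ is a polarization of $J_z^u$ at $\Gamma+f$.

To prove (2), define a \emph{stage} to be a pair $(U,Y)$, a datum, and an allowed $s$ which is not a wall, such that
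\[
U\subset G_{x_s}^+,\qquad Y+\fu^\perp\subset U\cdot\Sigma_s,\qquad\Phi(U,Y)(\Pi)\ne0 .
\]
By Lemma~\ref{hensel} we can start with $(I_n,t^{1-n}f)$. The datum consists of the grading by powers of $t$, the element $\Gamma=0$, and the triple $(t^{n-1}e,h,t^{1-n}f)$ obtained from that of Part~1. We take $s$ slightly greater than $n-1$.

\emph{Step 1.} At any stage, Lemma~\ref{kir} gives $Y'\in\Sigma_s$ and a natural epimorphism
\begin{equation}\label{step}
\Phi(U,Y)\longrightarrow\Phi(G_{x_s}^+,Y')
\end{equation}
whose target is nonzero on $\Pi$. Let $s_1\ge0$ be the largest wall below $s$. By continuity of degrees, $Y'\in\Sigma_{s_1}$. If $s_1=0$, then $Y'\in\Gamma+f+\fg_z$. The target of \eqref{step} is then $\cW$, and we stop.

\emph{Step 2.} Suppose that $s_1>0$, and put $x=x_{s_1}$. Let $\xi\in f+\fh^e$ be the component of $Y'-\Gamma$ of degree $-s_1$. By Claim~\ref{kostant}(2) and Lemma~\ref{slice}(1),
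\[
Y'+\fg_x\subset G_x^+(Y'+\fh^e_{x,0})\subset G_x^+Y'+\fg_{x_s}.
\]
So Lemma~\ref{kir}(3) gives an isomorphism of functors $\Phi(G_x^+,Y')\simeq\Phi(G_{x_s}^+,Y')$.

\emph{Step 3.} Let $\xi=\gamma+f'$ be the Jordan decomposition. Since $\xi$ is regular, $f'$ is a principal nilpotent element of $\fh'=\fh^\gamma$. Complete it to a homogeneous triple $(e',h',f')$ in $\fh'$. Together with $\Gamma+\gamma$ and the grading at $x$, this is a new datum. If $\fh'=\fh$, then $f'=f$, and we keep the old triple and the old walls.

For $\fc=(\fh')^{e'}$ we have $\fh=[\fh,\xi]+\fc$. By Lemma~\ref{slice}(1), $Y'$ is $G_x^+$-conjugate to some $Y''\in\Gamma+\gamma+f'+\fc_{x,(-s_1)+}$. The same lemma gives $Y''+\fg_x\subset G_x^+(Y''+\fc_{x,0})$. Thus $(G_x^+,Y'')$, the new datum, and any $s$ slightly smaller than $s_1$ form a new stage.

The algebra $\fh$ changes only finitely often. Between two changes we cross only finitely many walls. So the process stops, and we obtain $\Wh_n\twoheadrightarrow\cW$ with $\cW(\Pi)\ne0$.

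\emph{Step 4.} Let $\Gamma$ now be the final polar element. By (1), $\Phi_y(\Pi)\ne0$. It remains to show that every map \eqref{step} is bijective on $\Pi$.

Let $Y_1\in Y+\fu^\perp$ satisfy $\Phi(G_{x_s}^+,Y_1)(\Pi)\ne0$. By Corollary~\ref{support}, we can move $Y_1$ into $Z_\Gamma$ by adding an element of $\fg_{x_s}\subset\fu^\perp$. The result is $U$-conjugate to a point of $\Sigma_s\cap Z_\Gamma$. By Lemma~\ref{slice}(2), all such $Y_1$ lie in one $U$-orbit modulo $\fg_{x_s}$. Now apply Lemma~\ref{kir}(3).
\end{proof}

\section{Proofs of the main results}\label{end}
\subsection{Proof of Theorem \ref{simple}}
Take $\cW$ and $y$ from Proposition~\ref{descent}. Choose natural maps $i:\cW\to\Phi_y$ and $p:\Phi_y\to\cW$ with $pi=1$. Let $E\subset\cW(\Pi)$ be a nonzero $\End(\cW)$-submodule.

For $x\in\cB_H$, let $D_x$ be the sum of the images of $E$ under all natural transformations $\cW\to\Phi_x$. These spaces are $J_x$-stable and are permuted by $H(K)$. For $x'$ close to $x$, the projection maps $D_x$ into $D_{x'}$. It maps $D_x$ onto $D_{x'}$, because it has a natural section by Lemma~\ref{retract}.

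So $D$ is a subsystem, and $D_y\supset i(E)\ne0$. By Proposition~\ref{system}, $D_y=\Phi_y(\Pi)$. Hence $\cW(\Pi)=p(D_y)\subset E$. \qed

\subsection{Proof of Theorem \ref{main}}
We may assume that $\Wh_n(\Pi)\ne0$, and we keep the notation above. By Lemma~\ref{mono}(2), the space $\Wh_n(\Pi)=\cW(\Pi)$ has at most countable dimension. A simple module of countable dimension over a commutative $\CC$-algebra is a line. So (1) follows from Theorems~\ref{comm} and~\ref{simple}.

For (2), let $J$ be the product of $J_y$ and the stabilizer of $y$ in $H(K)$. This group is bounded and preserves $\fg_y$. It acts on $V=\Phi_y(\Pi)$ through its canonical lift.

Given a $J$-submodule $V'\subset V$, put $D_{ky}=kV'$ for $k\in H(K)$, and put $D_x=\Phi_x(\Pi)$ at all other points. The orbit $H(K)y$ is closed and discrete. By cuspidality, $\Phi_x(\Pi)=0$ for $x\ne y$ close to $y$. So $D$ is a subsystem, and Proposition~\ref{system} shows that $V$ is irreducible. It follows that $\cW(\Pi)=V_{P_A,\chi_{\Gamma+f}}$ is irreducible under the operators $p\circ k\circ i$, $k\in J$.

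Take for $i$ the section of Lemma~\ref{retract}. Then these operators are defined naturally on all smooth representations of $J$, with no reference to a level. By Theorem~\ref{comm} they commute on $\cW(\mM)$. Restricting functions to $J$ maps $\mM$ onto $\cS(J/U)$ for every normal pro-unipotent subgroup $U\subset J$. Since $V$ is a quotient of a direct sum of such modules, the operators commute on $\cW(\Pi)$. Thus this space is a line. \qed

\subsection{Proof of Corollary \ref{pgl2}}
Suppose that $\Wh(\Pi)=0$. By Lemma~\ref{tower}, $\Wh_n(\Pi)=0$ for all $n$. The group $T(O)$ acts transitively on the characters of $N(O/t^n)$ which are nontrivial on $N(t^{n-1}O)$. So $N(t^{n-1}O)$ acts trivially on $\Pi_{G^n}$.

For $n\ge2$, the conjugates of this subgroup generate $G^{n-1}/G^n$. Therefore $\Pi=\Pi_{G^1}$, and $N(O)$ acts trivially on $\Pi$, as do all its conjugates. The group which they generate in $\hG$ contains lifts of $\alpha^\vee(t)$ and $\alpha^\vee(\varpi)$. The commutator of these lifts is $\varpi^{\pm8}\in F^*$, which acts nontrivially at the critical level. So $\Wh(\Pi)\ne0$, and Theorem~\ref{main} applies. \qed

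\section{Questions}
\begin{enumerate}
\item Can admissibility in Theorem~\ref{main} be replaced by the condition $\End(\Pi)=\CC$?
\item Does Corollary~\ref{pgl2} hold for $\PGL(n)$?
\item Which Whittaker dimensions occur for noncuspidal representations at other levels?
\end{enumerate}

\begin{thebibliography}{GK2}
\bibitem[BZ]{BZ} J.~Bernstein and A.~Zelevinsky, \emph{Representations of the group $GL(n,F)$ where $F$ is a non-Archimedean local field}, Russian Math. Surveys 31 (1976).
\bibitem[BK]{BK} A.~Braverman and D.~Kazhdan, \emph{An analogue of irreducible cuspidal representations for the group $PGL(2)$ over a two-dimensional local field}, arXiv:2604.11735.
\bibitem[BK1]{BK1} A.~Braverman and D.~Kazhdan, \emph{Some examples of Hecke algebras for two-dimensional local fields}, Nagoya Math. J. 184 (2006).
\bibitem[CG]{CG} L.~Corwin and F.~Greenleaf, \emph{Representations of nilpotent Lie groups and their applications}, Cambridge University Press, 1990.
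\bibitem[FF]{FF} B.~Feigin and E.~Frenkel, \emph{Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras}, Internat. J. Modern Phys. A 7 (1992).
\bibitem[FK]{FK} M.~Finkelberg and D.~Kazhdan, \emph{An analogue of $\Gamma$-function for irreducible cuspidal representations of the group $GL(2)$ over a two-dimensional local field}, arXiv:2610.38371.
\bibitem[FP]{FP} D.~Fratila and D.~Prasad, \emph{Homological duality for covering groups of reductive $p$-adic groups}, arXiv:2106.00437.
\bibitem[GK]{GK} D.~Gaitsgory and D.~Kazhdan, \emph{Representations of algebraic groups over a 2-dimensional local field}, Geom. Funct. Anal. 14 (2004).
\bibitem[GK2]{GK2} D.~Gaitsgory and D.~Kazhdan, \emph{Algebraic groups over a 2-dimensional local field: irreducibility of certain induced representations}, arXiv:math/0409543.
\bibitem[GeK]{GeK} I.~Gelfand and D.~Kazhdan, \emph{Representations of the group $GL(n,K)$ where $K$ is a local field}, in: Lie groups and their representations, Halsted, 1975.
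\bibitem[Hi]{Hi} N.~Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology 31 (1992).
\bibitem[Kap]{Kap} M.~Kapranov, \emph{Double affine Hecke algebras and 2-dimensional local fields}, J. Amer. Math. Soc. 14 (2001).
\bibitem[KM]{KM} J.-L.~Kim and F.~Murnaghan, \emph{Character expansions and unrefined minimal $K$-types}, Amer. J. Math. 125 (2003).
\bibitem[Ko]{Ko} B.~Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963); \emph{On Whittaker vectors and representation theory}, Invent. Math. 48 (1978).
\bibitem[Mat]{Mat} N.~Matringe, \emph{Distinction for unipotent $p$-adic groups}, arXiv:1909.07289.
\bibitem[MS]{MS} R.~Meyer and M.~Solleveld, \emph{Resolutions for representations of reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. 647 (2010).
\bibitem[NY]{NY} B.~C.~Ng\^o and Z.~Yun, \emph{Character sheaves on loop Lie algebras: polar partition}, arXiv:2506.14584.
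\bibitem[Ob]{Ob} A.~Oblomkov, \emph{Double affine Hecke algebras and Calogero--Moser spaces}, Represent. Theory 8 (2004).
\bibitem[PS]{PS} S.~P.~Patel and P.~Singla, \emph{A multiplicity one theorem for groups of type $A_n$ over discrete valuation rings}, Proc. Amer. Math. Soc. 150 (2022).
\bibitem[Ra]{Ra} S.~Raskin, \emph{$W$-algebras and Whittaker categories}, arXiv:1611.04937.
\bibitem[Ro]{Ro} F.~Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, Lecture Notes in Math. 466, Springer, 1975.
\bibitem[Sh]{Sh} J.~Shalika, \emph{The multiplicity one theorem for $GL_n$}, Ann. of Math. 100 (1974).
\bibitem[Yu]{Yu} J.-K.~Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. 14 (2001).
\end{thebibliography}
\end{document}
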